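\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Weyl law for the observability and control of waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

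\begin{abstract}
We determine what fraction of the modes of a wave can be observed and controlled, with no loss of derivatives, from a region that need not satisfy the Geometric Control Condition. Call a set of Dirichlet eigenmodes of a bounded domain $\Omega\subset\R^n$ observable if the usual observability inequality from $(0,T)\times\omega$ holds on its span. We prove that the supremum of the densities of the observable sets equals the probability that a random ray of geometric optics visits $\omega$ during $(0,T)$.

This law holds in every dimension, for piecewise smooth domains, for every measurable $\omega$ and every $T>0$, and it has a boundary version. Below the threshold, the observability constant is bounded by an explicit average over rays. Above it, for regular $\omega$, no finite loss of derivatives restores the inequality.

When the billiard flow is ergodic, the modes can be chosen before the observation region. For $p<q$, a single set of lower density at least $p$ is observable from every open set, in every time, for which a fraction $q$ of the rays is seen.

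By duality, the same law governs exact controllability and exponential stabilization. In a stadium or a rational polygon, for instance, one can discard a set of modes of arbitrarily small density so that the remaining ones are exactly controllable from every non-empty open set. The proofs combine a Szeg\H{o} theorem for the observability Gramian, restricted invertibility, and an uncertainty principle along rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and first results}

\subsection{Problem formulation}

Let $\Omega\subset\R^n$, $n\geq1$, be a bounded connected open set. We assume that $\partial\Omega$ is Lipschitz, and of class $C^\infty$ outside a closed subset of zero surface measure. The smooth part of the boundary is denoted by $\partial_r\Omega$, and the outward unit normal by $\nu$. Let $A(x)$ be a real, symmetric, positive definite matrix, smooth near $\overline\Omega$, and put $\Delta_A=\operatorname{div}(A\nabla\,\cdot)$. We study
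\begin{equation}\label{wave}
\begin{cases}
\partial_t^2u-\Delta_Au=0&\text{in }\R\times\Omega,\\
u=0&\text{on }\R\times\partial\Omega,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
Let $\Lambda$ be the square root of the Dirichlet realization of $-\Delta_A$. Unmarked norms are those of $L^2(\Omega)$. Given a measurable set $\omega\subset\Omega$ and $T>0$, the observability inequality reads
\begin{equation}\label{obs}
c\,\big(\|u_0\|^2+\|\Lambda^{-1}u_1\|^2\big)\leq\int_0^T\!\!\int_\omega|u|^2\dd x\dd t .
\end{equation}

For smooth $\Omega$ and open $\omega$, the validity of \eqref{obs} for all solutions is essentially equivalent to the Geometric Control Condition (GCC): every ray must meet $\omega$ during $(0,T)$, see \cite{RT,BLR,BG}. One ray avoiding $\overline\omega$ is enough to destroy the inequality, and the criterion makes no difference between a region that misses few rays and a region that misses most of them.

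Dehman, Ervedoza and Zuazua \cite{DEZ} asked for which classes of solutions \eqref{obs} survives when $\omega$ is arbitrary. They proved it for initial data supported in a set $\overline{\mathcal O}$ all of whose rays meet $\omega$ before time $T$. Such a class is tied to the initial time, since the wave group does not preserve it. It may also be reduced to data supported in $\omega$ itself. Here we consider the classes that the wave group does preserve, those spanned by eigenmodes, and we determine how large they can be.

Fix any real orthonormal basis $(\varphi_j)_{j\geq1}$ of $L^2(\Omega)$ with $\Lambda\varphi_j=\lambda_j\varphi_j$ and $\lambda_1\leq\lambda_2\leq\cdots$. For $J\subset\N=\{1,2,\dots\}$, let $H_J$ be the closed span of $(\varphi_j)_{j\in J}$, and $\Pi_J$ the orthogonal projector onto $H_J$. A solution \emph{has modes in $J$} if $u(t)\in H_J$ for all $t$.

\begin{defi}
The set $J$ is \emph{observable from $\omega$ in time $T$}, with constant $c>0$, if \eqref{obs} holds for all solutions with modes in $J$. Its upper and lower \emph{densities} $\overline d(J)$ and $\underline d(J)$ are the upper and lower limits of $\#(J\cap[1,N])/N$ as $N\to\infty$. If they coincide, their value is the density of $J$.
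\end{defi}

Put $|\xi|_x^2=\xi\cdot A(x)\xi$ and $S^*\Omega=\{(x,\xi):x\in\Omega,\ |\xi|_x=1\}$, and let $\mu$ be the Liouville probability measure on $S^*\Omega$. Almost every $\rho\in S^*\Omega$ generates a ray $t\mapsto x_\rho(t)$, reflected at the boundary by the law of geometric optics. The corresponding billiard flow $\phi_t$ preserves $\mu$ (see Section \ref{sec-rays}). We define
\[
g_{\omega,T}(\rho)=\int_0^T\one_\omega(x_\rho(t))\dd t,\qquad
\theta(\omega,T)=\mu\{g_{\omega,T}>0\},\qquad
\theta(\omega)=\lim_{T\to\infty}\theta(\omega,T).
\]
For open $\omega$, the number $\theta(\omega,T)$ is simply the fraction of the rays that meet $\omega$ during $(0,T)$.

\subsection{Main results}

The first theorem says that the fraction of observable modes equals the fraction of observed rays.

\begin{theorem}\label{thm-main}
Let $\omega\subset\Omega$ be measurable and $T>0$.
\begin{enumerate}
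\item If $J$ is observable from $\omega$ in time $T$ with constant $c$, then
\[
\overline d(J)\leq\mu\{g_{\omega,T}\geq2c\}\leq\theta(\omega,T).
\]
\item Let $0<p<\theta(\omega,T)$. Then
\begin{equation}\label{cp}
c_p:=\frac12\,\sup_{s>0}\bigg\{(1-p)\Big(\int_{S^*\Omega}\frac{\dd\mu}{g_{\omega,T}+s}\Big)^{-1}-s\bigg\}
\end{equation}
is positive. For every $c\in(0,c_p)$, some set of density $p$ is observable from $\omega$ in time $T$ with constant $c$. If the constant is not prescribed, this set can be chosen to contain any given finite set.
\end{enumerate}
In particular, the supremum of the densities of the observable sets is $\theta(\omega,T)$.
\end{theorem}

\begin{rema}
Suppose that a fraction $\theta_\gamma>p$ of the rays spends a time at least $\gamma>0$ in $\omega$. Bounding $g_{\omega,T}$ below by $\gamma$ on these rays and by $0$ elsewhere, and optimizing in $s$, gives
\[
c_p\geq\frac\gamma2\Big(\sqrt{\theta_\gamma(1-p)}-\sqrt{p(1-\theta_\gamma)}\Big)^2 .
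\]
Item (1) shows that the density $\theta(\omega,T)$ itself is not attained when $\mu\{0<g_{\omega,T}<\gamma\}>0$ for all $\gamma>0$. Under the GCC one has $\theta=1$, and the theorem of \cite{BLR} gives the stronger conclusion that $J=\N$ is observable.
\end{rema}

Next, let $\Gamma$ be an open subset of $\partial\Omega$ with $\overline\Gamma\subset\partial_r\Omega$. We say that $J$ is observable from $\Gamma$ in time $T$ if, for some $c>0$, all finite energy solutions with modes in $J$ satisfy
\begin{equation}\label{obs-b}
c\,\big(\|\Lambda u_0\|^2+\|u_1\|^2\big)\leq\int_0^T\!\!\int_\Gamma|\partial_\nu u|^2\dd\sigma\dd t .
\end{equation}
Let $\theta(\Gamma,T)$ be the measure of the set of rays that are reflected on $\Gamma$ during $(0,T)$.

\begin{theorem}\label{thm-bdry}
For every $p\in(0,\theta(\Gamma,T))$, some set of density $p$ is observable from $\Gamma$ in time $T$. Conversely, if $\overline\Gamma\setminus\Gamma$ has zero surface measure, every set observable from $\Gamma$ in time $T$ has upper density at most $\theta(\Gamma,T)$.
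\end{theorem}

In these statements $J$ depends on the observation region. For ergodic billiards this dependence can be removed, at an arbitrarily small cost in density.

\begin{theorem}\label{thm-univ}
Assume that the billiard flow is ergodic, and let $0<p<q\leq1$. There is a set $J$ with $\underline d(J)\geq p$ which is observable from $\omega$ in time $T$ for \emph{every} open $\omega\subset\Omega$ and \emph{every} $T>0$ such that
\begin{equation}\label{frac}
\theta(\omega,T)\geq q .
\end{equation}
The same set is observable from $\Gamma$ in time $T$ whenever $\theta(\Gamma,T)\geq q$.
\end{theorem}

By Theorem \ref{thm-main}, this set is not observable when $\theta(\omega,T)<p$, and $q-p$ is as small as we wish. So for waves with modes in $J$, the requirement of the GCC that all rays be observed is replaced by the requirement that a given fraction of them be observed, no matter which ones.

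\subsection{Examples}

In this subsection $A$ is the identity matrix.

\medskip\noindent\textbf{A $1$-d example.} Take $\Omega=(-1,1)$ and $\omega=\{3/4<|x|<1\}$, as in \cite{DEZ}. Then $\theta(\omega,T)=\min(1,1/4+T/2)$. The critical density grows linearly until the GCC time $3/2$.

\medskip\noindent\textbf{Multi-d examples.}
\begin{enumerate}
\item Let $\Omega$ be the unit disc and $\omega$ the concentric open disc of radius $r$. The angular momentum of a random ray has density $\frac2\pi\sqrt{1-\ell^2}$ on $[-1,1]$, and a ray meets $\omega$ exactly when $|\ell|<r$. Hence
\[
\theta(\omega,T)=\frac2\pi\big(\arcsin r+r\sqrt{1-r^2}\big)\qquad\text{for }T\geq2 .
\]
For $r=1/2$ this is about $61\%$. The support condition of \cite{DEZ} forces $\overline{\mathcal O}\subset\omega$ here, and $\omega$ fills $25\%$ of the disc.
\item Let $\Omega$ be a stadium, which is ergodic \cite{Bu}. A small set $\omega$ fails the GCC in every time, because of the bouncing ball rays. Yet $\theta(\omega)=1$ as soon as $|\omega|>0$. By the ergodic theorem and \eqref{cp}, for every $p<1$,
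\[
\liminf_{T\to\infty}\frac{c_p}{T}\geq\frac{(1-p)|\omega|}{2|\Omega|}.
\]
\item In a planar domain, a ray is reflected on $\Gamma$ on average $|\Gamma|/(\pi|\Omega|)$ times per unit time. So $\theta(\Gamma,T)\leq T|\Gamma|/(\pi|\Omega|)$, with equality if no ray is reflected twice on $\Gamma$ within time $T$.
\end{enumerate}

\subsection{Some relevant consequences}

By duality, $\theta(\omega,T)$ is also the critical density of the modes that can be exactly controlled from $\omega$ in time $T$, and $\theta(\omega)$ is the critical density for exponential stabilization (Section \ref{sec-control}). Since the classes $H_J$ are invariant, their observability passes to the Schr\"odinger equation (Corollary \ref{cor-schr}). This gives answers, for spectral classes, to the questions on stabilization and on Schr\"odinger equations raised in \cite[Section 6]{DEZ}.

Earlier general results without the GCC are of three kinds.
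\begin{itemize}
\item One can keep all solutions and weaken the inequality. The constant then depends exponentially on the frequency \cite{Le,Ro,LL}.
\item One can keep the inequality and restrict the support of the data, as in \cite{DEZ}. The relative phase space volume $\mu\{x\in\mathcal O\}$ of such a class never exceeds $\theta(\omega,T)$.
\item One can observe eigenfunctions one at a time. Quantum ergodicity \cite{GL,ZZ} and the randomized observability constant of \cite{PTZ} concern the numbers $\int_\omega\varphi_j^2$. They give no bound for arbitrary superpositions of modes, which \eqref{obs} requires.
\end{itemize}
To our knowledge, the critical density had not been identified before.

The model for Theorem \ref{thm-main} comes from sampling theory. Landau \cite{La} bounded the density of a Riesz sequence of exponentials on a set by the measure of that set. Bourgain and Tzafriri \cite{BT} obtained Riesz sequences of positive density from their restricted invertibility theorem, and Bownik and van Velthoven \cite{BV} recently obtained densities close to the critical one in great generality. Theorem \ref{thm-univ} is a dynamical analogue of the universal sets of Olevskii and Ulanovskii \cite{OU} and of Matei and Meyer \cite{MM}. For a vibrating string, our theorems essentially reduce to these facts on exponentials. In general the eigenfunctions are unknown, and the threshold has to be extracted from the dynamics of the rays.

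\subsection{Methodology of proof}

The argument has three ingredients.
\begin{itemize}
\item Almost every Gaussian wave packet is an approximate eigenvector of the observability Gramian, with eigenvalue $g_{\omega,T}(\rho)$. Averaging over packets gives a Szeg\H{o} theorem. On closed manifolds with a smooth weight, this would follow from the pseudodifferential description of the Gramian \cite{DL} and the Szeg\H{o} theorem of \cite{Gu}. Working ray by ray lets us ignore corners and glancing rays, and allows measurable $\omega$.
\item In long frequency blocks, restricted invertibility turns information on most eigenvalues into a uniform lower bound on most coordinates. Short gaps decouple the blocks.
\item For Theorem \ref{thm-univ}, we start from the explicit set of those $j$ for which $e^{-i\tau\lambda_j}$ lies in a fixed arc. Along a ray, an invisible wave with such frequencies defines a band-limited sequence that vanishes whenever the ray is observed. The ergodic theorem and Jensen's formula force this sequence to be zero.
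\end{itemize}

\subsection{Outline}

Section \ref{sec-proofs} proves the three main theorems from two trace formulas, which are established in Section \ref{sec-geo}. Section \ref{sec-further} contains further observability results, and Section \ref{sec-control} the consequences for control. Section \ref{sec-open} lists some open problems.

\section{Proofs of the main results}\label{sec-proofs}

Solutions are complex valued. We write $U(t)=e^{-it\Lambda}$, $N(\lambda)=\#\{j:\lambda_j\leq\lambda\}$, and $E_h=\one_{[0,1]}(h\Lambda)$ for $h>0$. Weyl's law states that
\begin{equation}\label{weyl}
N(\lambda)\sim\kappa\lambda^n,\qquad\kappa=(2\pi)^{-n}|\cB|,\qquad\cB=\{(x,\xi):x\in\Omega,\ 0<|\xi|_x<1\}.
\end{equation}
Densities can therefore be computed from the ratio $\#\{j\in J:\lambda_j\leq\lambda\}/N(\lambda)$.

Every solution of \eqref{wave} with data in $L^2\times H^{-1}$ can be written
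\begin{equation}\label{split}
u(t)=U(t)f_++U(-t)f_-,\qquad f_\pm=\tfrac12(u_0\pm i\Lambda^{-1}u_1).
\end{equation}
The finite energy solutions are the images of these under $\Lambda^{-1}$. Thus both \eqref{obs} and \eqref{obs-b} take the form
\begin{equation}\label{obs-pm}
2c\,\big(\|f_+\|^2+\|f_-\|^2\big)\leq\int_0^T\big\|\cC_0\big(U(t)f_++U(-t)f_-\big)\big\|^2\dd t,\qquad f_\pm\in H_J,
\end{equation}
with $\cC_0=\one_\omega$ or $\cC_0=\one_\Gamma\,\partial_\nu\Lambda^{-1}$. In the second case the norm on the right is that of $L^2(\partial\Omega)$.

\subsection{The Gramian}

We use two kinds of weighted observations, each with an associated function $g$ on $S^*\Omega$.
\begin{enumerate}
\item[(I)] $\cC=\one_\omega$, the weight $\chi(t)\geq0$ is bounded, measurable and compactly supported, and
\[
g(\rho)=\int_\R\chi(t)\one_\omega(x_\rho(t))\dd t .
\]
\item[(B)] $\cC=\sqrt b\,\partial_\nu\Lambda^{-1}$ with $0\leq b\in C_c^\infty(\partial_r\Omega)$, the weight is $0\leq\chi\in C_c^\infty(\R)$, and
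\[
g(\rho)=4\sum_k\chi(t_k)\,b(x_\rho(t_k))\,\frac{\nu\cdot A\xi_k}{(\nu\cdot A\nu)^2}.
\]
Here the $t_k$ are the reflection times and $\xi_k$ is the incident unit covector. The last factor is evaluated at $x_\rho(t_k)$, and is positive.
\end{enumerate}
In both cases the Gramian $G$ is defined, first on finite sums of eigenfunctions, by
\[
\langle Gf,f'\rangle=\int_\R\chi(t)\,\langle\cC U(t)f,\cC U(t)f'\rangle\dd t .
\]
The following Szeg\H{o} theorem is proved in Section \ref{sec-traces}.

\begin{lemma}\label{lem-szego}
The operator $G\geq0$ is bounded on $L^2(\Omega)$. For every continuous function $F$ on $[0,\infty)$,
\[
\lim_{h\to0}\frac{\tr\big(E_hF(E_hGE_h)E_h\big)}{N(1/h)}
=\lim_{h\to0}\frac{\tr\big(E_hF(G)E_h\big)}{N(1/h)}
=\int_{S^*\Omega}F(g)\dd\mu .
\]
\end{lemma}

For an integer $k\geq0$, put $P_k=\one_{(k,k+1]}(\Lambda)$.

\begin{lemma}\label{lem-orth}
If $\chi$ is smooth, there is $C$ such that, for all $f\in\Ran P_k$ and $f'\in\Ran P_l$,
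\[
\Big|\int_\R\chi(t)\,\langle\cC U(t)f,\cC U(\pm t)f'\rangle\dd t\Big|\leq\frac{C\,\|f\|\,\|f'\|}{(1+|k\mp l|)^2}.
\]
\end{lemma}

\begin{proof}
Since all Gramians are bounded, $\int_I\|\cC U(\pm t)f\|^2\dd t\leq C_I\|f\|^2$ on each bounded interval $I$. The $m$-th derivative of $Z(t)=e^{ikt}\cC U(t)f$ is $e^{ikt}\cC U(t)(ik-i\Lambda)^mf$, and $\|(k-\Lambda)^mf\|\leq\|f\|$. So these derivatives are $O(\|f\|)$ in $L^2(I)$, uniformly in $k$. The same holds for $Z_1(t)=e^{\pm ilt}\cC U(\pm t)f'$. The integral equals $\int\chi\,e^{-i(k\mp l)t}\langle Z,Z_1\rangle\dd t$, and we integrate by parts twice.
\end{proof}

\subsection{Selection of the modes}

We need the following form of restricted invertibility. It is known, and comes from the barrier method of Batson, Spielman and Srivastava, see \cite{SS,NY,Rav}. We include its short proof.

\begin{lemma}\label{lem-matrix}
Let $M\geq0$ be a Hermitian matrix of size $N$, let $s>0$ and $\Phi=\tr(M+s)^{-1}$. For every integer $0\leq m<N$, some principal submatrix of $M$ of size $N-m$ is bounded below by $m/\Phi-s$.
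\end{lemma}

\begin{proof}
Put $\delta=1/\Phi$. Starting from $a=-s$, it suffices to apply the following step $m$ times. If $M$ has size at least $2$, $M>a$ and $\tr(M-a)^{-1}\leq\Phi$, then deleting a suitable row and the corresponding column gives a matrix $M'>a+\delta$ with $\tr(M'-a-\delta)^{-1}\leq\Phi$.

Let $R=(M-a)^{-1}$. As the size is at least $2$, every eigenvalue of $R$ is smaller than $\Phi$. Hence $M>a+\delta$, and so are its principal submatrices. Put $R_1=(M-a-\delta)^{-1}$ and $X=\tr(RR_1)$. From $R_1=R+\delta RR_1$ and the Cauchy--Schwarz inequality $X^2\leq\tr R\cdot\tr(RR_1^2)$, we get
\[
\tr R_1=\tr R+\delta X,\qquad
\tr R_1^2=X+\delta\tr(RR_1^2)\geq X\,\frac{\tr R_1}{\tr R}\geq\delta X\tr R_1 .
\]
So there is an index $i$ with $(R_1^2)_{ii}\geq\delta X\,(R_1)_{ii}$. Delete it. By the Schur complement formula,
\[
\tr(M'-a-\delta)^{-1}=\tr R_1-\frac{(R_1^2)_{ii}}{(R_1)_{ii}}\leq\tr R\leq\Phi.\qedhere
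\]
\end{proof}

\begin{proposition}\label{prop-select}
Let $B\geq0$ be a bounded operator on $L^2(\Omega)$ and $s>0$. Assume that
\begin{equation}\label{hyp}
\|P_kBP_l\|\leq\frac C{(1+|k-l|)^2},\qquad
\lim_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\leq\lambda}\langle(B+s)^{-1}\varphi_j,\varphi_j\rangle=r .
\end{equation}
Let $p\in(0,1)$ and $\beta<(1-p)/r-s$. There is a set $J$ of density $p$ such that $\langle Bf,f\rangle\geq\beta\|f\|^2$ for all $f\in H_J$.
\end{proposition}

\begin{proof}
Fix $\beta<\beta_1<(1-p)/r-s$, and an integer $\ell$ so large that $2C\sum_{k>\ell}k^{-2}\leq\beta_1-\beta$. Let $S(\lambda)$ be the sum in \eqref{hyp}. By \eqref{weyl}, there is a nonincreasing function $\varepsilon(\lambda)\geq1/\lambda$ tending to $0$ such that, for large $\lambda$,
\[
|N(\lambda)-\kappa\lambda^n|+|S(\lambda)-r\kappa\lambda^n|\leq\varepsilon(\lambda)\lambda^n .
\]
Starting from a large integer $a_1$, define $a_{m+1}=a_m+\lceil a_m\sqrt{\varepsilon(a_m)}\rceil$. Then $a_{m+1}/a_m\to1$ and $a_{m+1}-a_m\to\infty$. Put
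\[
W_m=\{j:a_m<\lambda_j\leq a_{m+1}-\ell\},\qquad N_m=\#W_m .
\]
The remainders $O(\varepsilon(a_m)a_m^n)$ are negligible compared with $a_{m+1}^n-a_m^n$. Hence
\[
N_m\sim\kappa(a_{m+1}^n-a_m^n),\qquad
\sum_{j\in W_m}\langle(B+s)^{-1}\varphi_j,\varphi_j\rangle\sim rN_m .
\]

Let $B_m$ be the matrix $(\langle B\varphi_k,\varphi_j\rangle)_{j,k\in W_m}$. For a positive invertible operator $M$, one has $\langle M^{-1}f,f\rangle=\sup_v\{2\operatorname{Re}\langle f,v\rangle-\langle Mv,v\rangle\}$. Restricting $v$ to $H_{W_m}$ gives
\[
\tr(B_m+s)^{-1}\leq\sum_{j\in W_m}\langle(B+s)^{-1}\varphi_j,\varphi_j\rangle=(r+o(1))N_m .
\]
By Lemma \ref{lem-matrix}, for all $m$ larger than some $m_0$ there is $I_m\subset W_m$ with $\#I_m=\lceil pN_m\rceil$ and $B\geq\beta_1$ on $H_{I_m}$.

Let $J=\bigcup_{m>m_0}I_m$. We have $\#\{j\in J:\lambda_j\leq a_m\}\sim p\kappa a_m^n$ and $a_{m+1}/a_m\to1$, so $J$ has density $p$. For $f\in H_J$, two pieces $P_kf$ and $P_lf$ lying in different blocks satisfy $|k-l|>\ell$. Therefore
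\[
\langle Bf,f\rangle\geq\sum_{m>m_0}\langle B\Pi_{I_m}f,\Pi_{I_m}f\rangle-C\sum_{|k-l|>\ell}\frac{\|P_kf\|\,\|P_lf\|}{|k-l|^2}\geq\beta\|f\|^2.\qedhere
\]
\end{proof}

The next lemma passes from the Gramian to the wave equation. Its second item is the classical compactness-uniqueness argument of \cite{BLR}.

\begin{lemma}\label{lem-wave}
The following statements hold for interior and for boundary observation.
\begin{enumerate}
\item Let $\chi$ be smooth with $\chi\leq\one_{(0,T)}$, and let $b\leq\one_\Gamma$ in case {\rm(B)}. Assume that $G\geq2c_1$ on $H_J$, and let $0<c<c_1$. For large $R$, the set $\{j\in J:\lambda_j>R\}$ is observable in time $T$ with constant $c$.
\item Let $|\omega|>0$, or $\Gamma\neq\emptyset$. If $J$ is observable in time $T'$ and $F\subset\N$ is finite, then $J\cup F$ is observable in every time $T>T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $\varphi_j$ are real, so $H_J$ is stable under conjugation and $\|\cC U(-t)f_-\|=\|\cC U(t)\overline{f_-}\|$. The right-hand side of \eqref{obs-pm} is therefore at least
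\[
\langle Gf_+,f_+\rangle+\langle G\overline{f_-},\overline{f_-}\rangle
-2\Big|\int\chi\,\langle\cC U(t)f_+,\cC U(-t)f_-\rangle\dd t\Big| .
\]
If all frequencies exceed $R$, the last term is $O(R^{-1})\|f_+\|\,\|f_-\|$, by Lemma \ref{lem-orth} and Schur's test.

(2) We may assume $F\cap J=\emptyset$. Let $\|u\|_*$ be the norm of the data in \eqref{obs} or \eqref{obs-b}, and $\|u\|_S$ the norm of the observation over $(0,S)$. For solutions with modes in $J\cup F$ and for $S\geq T'$,
\[
\|u\|_*\leq C\|u\|_S+C\|\Pi_Fu\|_* .
\]
Since $\Pi_F$ has finite rank, the observation map has closed range and a finite dimensional kernel $\cN(S)$. It remains to show that $\cN(T)=\{0\}$.

The spaces $\cN(S)$ decrease with $S$, so $\cN(S_1)=\cN(S_2)$ for some $T'<S_1<S_2<T$. This space is stable under the time translations by $s\in[0,S_2-S_1]$, hence under $\partial_t$. If it were not zero, it would contain a solution $e^{\pm i\lambda t}\varphi(x)$, where $\varphi$ is an eigenfunction with $\varphi=0$ a.e.\ in $\omega$, or $\partial_\nu\varphi=0$ on $\Gamma$. This is impossible: nodal sets of eigenfunctions have measure zero, and Cauchy data on $\Gamma$ determine $\varphi$, both by elliptic unique continuation. So $\cN(T)\subset\cN(S_2)=\{0\}$.
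\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

(1) Take $\chi=\one_{(0,T)}$, so that $g=g_{\omega,T}$. Choosing $f_-=0$ in \eqref{obs-pm} gives $G\geq2c$ on $H_J$. By the min-max principle, $E_hGE_h$ has at least $\#\{j\in J:\lambda_j\leq1/h\}$ eigenvalues in $[2c,\infty)$. By Lemma \ref{lem-szego}, $\overline d(J)\leq\int F(g)\dd\mu$ for every continuous $F\geq\one_{[2c,\infty)}$. Let $F$ decrease to this indicator function.

(2) As $s\to0$, we have $s\int(g_{\omega,T}+s)^{-1}\dd\mu\to1-\theta(\omega,T)<1-p$. Hence $c_p>0$. Let $c<c_1<c_p$. By monotone convergence, there are $s>0$ and a smooth weight $0\leq\chi\leq\one_{(0,T)}$ whose function $g$ satisfies
\[
2c_1<\frac{1-p}r-s,\qquad r=\int_{S^*\Omega}\frac{\dd\mu}{g+s}.
\]
Lemmas \ref{lem-szego} and \ref{lem-orth} show that $B=G$ satisfies \eqref{hyp}. Proposition \ref{prop-select} gives a set of density $p$ on whose span $G\geq2c_1$. By Lemma \ref{lem-wave}(1), it becomes observable with constant $c$ after finitely many elements are removed.

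For the last assertion, choose $T'<T$ with $\theta(\omega,T')>p$, construct the set in time $T'$, and apply Lemma \ref{lem-wave}(2). \qed

\subsection{Proof of Theorem \ref{thm-bdry}}

Choose smooth $\chi$ and $b$ with values in $[0,1]$, such that $\{\chi>0\}=(0,T)$ and $\{b>0\}=\Gamma$. Then $\mu\{g>0\}=\theta(\Gamma,T)$. For $p<\theta(\Gamma,T)$ and small $s$, the number $(1-p)/r-s$ is positive as above. We conclude by Proposition \ref{prop-select} and Lemma \ref{lem-wave}(1).

Conversely, let $J$ be observable. Take smooth $\chi\geq\one_{[0,T]}$ and $b\geq\one_{\overline\Gamma}$. The proof of Theorem \ref{thm-main}(1) gives $\overline d(J)\leq\mu\{g>0\}$. Now let the supports of $\chi$ and $b$ decrease to $[0,T]$ and $\overline\Gamma$. Almost every ray has finitely many reflections in bounded time, so $\overline d(J)$ is at most the measure of the rays reflected on $\overline\Gamma$ during $[0,T]$. This equals $\theta(\Gamma,T)$, because the rays reflected on the null set $\overline\Gamma\setminus\Gamma$, or at time $0$ or $T$, form a null set. \qed

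\subsection{Proof of Theorem \ref{thm-univ}}

Call $\tau>0$ \emph{admissible} if, for almost every $\rho$, the points $x_\rho(m\tau)$, $m\in\Z$, lie in $\Omega$ and are pairwise distinct. Almost every $\tau$ is admissible. Indeed, the times at which a ray hits the boundary or returns to its starting point form a discrete set, and we apply Fubini's theorem and the invariance of $\mu$.

Let $\mathsf S$ be the shift $\delta_m\mapsto\delta_{m+1}$ of $\ell^2(\Z)$. The following lemma is also proved in Section \ref{sec-traces}.

\begin{lemma}\label{lem-shift}
Let $\tau$ be admissible.
\begin{enumerate}
\item The sequence $(e^{-i\tau\lambda_j})_{j\geq1}$ is equidistributed on the unit circle.
\item Let $\psi\geq0$ be continuous on the unit circle, and let $G$ be a Gramian with associated function $g$. Put
\[
B=G+\psi(U(\tau)),\qquad B_\rho=\operatorname{diag}\big(g(\phi_{m\tau}\rho)\big)_{m\in\Z}+\psi(\mathsf S).
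\]
For almost every $\rho$, the operator $B_\rho$ is bounded on $\ell^2(\Z)$. For every continuous $F$ on $[0,\infty)$,
\[
\lim_{h\to0}\frac{\tr\big(E_hF(B)E_h\big)}{N(1/h)}=\int_{S^*\Omega}\langle F(B_\rho)\delta_0,\delta_0\rangle\dd\mu(\rho).
\]
\end{enumerate}
\end{lemma}

If the flow is ergodic and the map $\phi_\tau$ is not, then the flow has an eigenvalue in $(2\pi/\tau)\Z\setminus\{0\}$. This happens for at most countably many $\tau$. So we can fix an admissible $\tau$ such that $\phi_\tau$ is ergodic. Fix also $q'\in(p,q)$, and put
\[
I=\{e^{i\alpha}:|\alpha|\leq\pi q'\},\qquad\psi=\operatorname{dist}(\cdot,I),\qquad J_0=\{j:e^{-i\tau\lambda_j}\in I\}.
\]
The set $J_0$ has density $q'$, and $\psi(U(\tau))$ vanishes on $H_{J_0}$.

\begin{lemma}\label{lem-band}
Let $G$ be a Gramian with smooth $\chi$ and $\mu\{g>0\}>q'$. For every $\varepsilon\in(0,1)$, there are a set $J'$ of density $1-\varepsilon$ and $\beta>0$ such that $G\geq\beta$ on $H_{J_0\cap J'}$.
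\end{lemma}

\begin{proof}
Put $\vartheta=\mu\{g>0\}$. We first show that $B_\rho$ is injective for almost every $\rho$. Let $B_\rho f=0$. Both terms of $B_\rho$ are nonnegative, so $\psi(\mathsf S)f=0$, and $f_m=0$ whenever $g(\phi_{m\tau}\rho)>0$.

The first condition means that $\widehat f(\alpha)=\sum_mf_me^{im\alpha}$ is supported in $|\alpha|\leq\pi q'$, modulo $2\pi$. Thus $f_m=\mathcal F(m)$, where
\[
\mathcal F(z)=\frac1{2\pi}\int_{-\pi q'}^{\pi q'}\widehat f(\alpha)e^{-iz\alpha}\dd\alpha
\quad\text{is entire, and}\quad|\mathcal F(z)|\leq Ce^{\pi q'|\operatorname{Im}z|}.
\]
By the second condition and the ergodic theorem for $\phi_{\pm\tau}$, for almost every $\rho$ the number $n(R)$ of zeros of $\mathcal F$ in $|z|\leq R$ is at least $(2\vartheta-o(1))R$. If $\mathcal F\not\equiv0$, Jensen's formula gives
\[
(2\vartheta-o(1))R\leq\int_1^R\frac{n(t)}t\dd t\leq\frac1{2\pi}\int_0^{2\pi}\log|\mathcal F(Re^{i\alpha})|\dd\alpha+O(1)\leq2q'R+O(1).
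\]
This contradicts $\vartheta>q'$. Hence $f=0$.

By the spectral theorem and dominated convergence, the quantity
\[
r(s)=\int\langle(B_\rho+s)^{-1}\delta_0,\delta_0\rangle\dd\mu
\]
therefore satisfies $s\,r(s)\to0$ as $s\to0$. Choose $s$ with $\varepsilon/r(s)-s>0$. The operator $B$ satisfies \eqref{hyp}, by Lemmas \ref{lem-orth} and \ref{lem-shift}, since $\psi(U(\tau))$ commutes with the $P_k$. Proposition \ref{prop-select}, applied with density $1-\varepsilon$, gives $J'$ and $\beta>0$ such that $B\geq\beta$ on $H_{J'}$. On $H_{J_0\cap J'}$ we have $B=G$.
\end{proof}

\begin{lemma}\label{lem-inter}
Let $J_0$ have density $d$, and for $i\geq1$ let $J_i$ have density $1-\varepsilon_i<1$. There is $J\subset J_0$ with $\underline d(J)\geq d-2\sum_i\varepsilon_i$ such that $J\setminus J_i$ is finite for every $i$.
\end{lemma}

\begin{proof}
Choose $N_i$ such that at most $2\varepsilon_iN$ integers of $[1,N]$ lie outside $J_i$ whenever $N\geq N_i$. For each $i$, remove from $J_0$ the integers $j\geq N_i$ that are not in $J_i$. At most $2N\sum_i\varepsilon_i$ integers of $[1,N]$ are removed.
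\end{proof}

We can now finish the proof. Fix a countable basis of open sets of $\Omega$, and a countable basis of relatively compact open sets of $\partial_r\Omega$. Enumerate as $(O_i,T_i)$ the pairs such that $O_i$ is a finite union of sets from one of these bases, $T_i$ is rational, and $\theta(O_i,T_i)>q'$. For each $i$, choose a smooth weight $\chi$ with values in $[0,1]$ and positivity set $(0,T_i)$. In the boundary case, choose $b$ likewise with positivity set $O_i$. The resulting Gramian $G_i$ satisfies $\mu\{g_i>0\}>q'$.

Take $\varepsilon_i>0$ with $2\sum_i\varepsilon_i<q'-p$. Let $J_i$ be given by Lemma \ref{lem-band} for $G_i$ and $\varepsilon_i$, and let $J$ be given by Lemma \ref{lem-inter}. Then $\underline d(J)\geq p$. For each $i$, the Gramian $G_i$ is bounded below by a positive constant on $H_{J\cap J_i}$, and $J\setminus J_i$ is finite. By the two items of Lemma \ref{lem-wave}, $J$ is observable from $O_i$ in every time larger than $T_i$.

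Finally, let $\omega$ be open with $\theta(\omega,T)\geq q>q'$. By monotone convergence, $O_i\subset\omega$ and $T_i<T$ for some $i$. So $J$ is observable from $\omega$ in time $T$. The same argument applies to $\Gamma$. \qed

\section{Some geometric facts, wave packets and traces}\label{sec-geo}

\subsection{Regular rays}\label{sec-rays}

Inside $\Omega$, a ray $(x(t),\xi(t))$ follows the Hamiltonian flow of $|\xi|_x$. At a point of $\partial_r\Omega$, an incident covector $\xi^-$ with $\nu\cdot A\xi^->0$ is replaced by
\begin{equation}\label{reflect}
\xi^+=\xi^--2\,\frac{\nu\cdot A\xi^-}{\nu\cdot A\nu}\,\nu .
\end{equation}
A ray is \emph{regular} if it is defined for all $t\in\R$, meets the boundary only at such transversal reflections, and has finitely many of them in each bounded interval.

We use the following classical facts, see \cite[Chapter 6]{CFS} and \cite{ZZ}. Almost every ray is regular, and the flow $\phi_t$ preserves $\mu$. The rays that hit a given null subset of $\partial\Omega$, or that hit $\partial\Omega$ at a given time, form a null set.

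The function $|\xi(t)|_{x(t)}$ is constant along a ray, and $x(t)$ depends only on the direction of $\xi(0)$. We extend functions on $S^*\Omega$ by homogeneity of degree zero. Then $\int f\dd\mu=|\cB|^{-1}\int_\cB f\dd x\dd\xi$.

\subsection{Wave packets}

In this section, $o(1)$ and $O(h^k)$ refer to $L^2(\Omega)$ as $h\to0$, unless another norm is mentioned. No uniformity with respect to the ray will be needed.

Let $x\in\Omega$ and $\xi\neq0$. A \emph{packet at $(x,\xi)$} is a family
\[
v_h(y)=h^{-n/4}\sum_{k=0}^Kh^ka_k(y)\,e^{i\Phi(y)/h},\qquad a_k\in C_c^\infty(\Omega),
\]
where $\Phi$ is smooth, $\Phi(x)$ is real, ${\rm d}\Phi(x)=\xi$, and $\operatorname{Im}\Phi(y)\geq\gamma|y-x|^2$ on the supports of the $a_k$, for some $\gamma>0$.

\begin{lemma}\label{lem-packet}
Let $v_h$ be a packet at $(x,\xi)$.
\begin{enumerate}
\item If $x$ is a Lebesgue point of $w\in L^\infty(\Omega)$, then $wv_h=w(x)v_h+o(1)$.
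\item If $L$ is a differential operator of order $m$ with smooth coefficients and principal symbol $\ell$, then $h^mLv_h$ is a packet at $(x,\xi)$, equal to $\ell(x,\xi)v_h+o(1)$.
\item If $F$ is a Borel function on $(0,\infty)$, continuous at $|\xi|_x$, with $|F(\sigma)|\leq C(\sigma+1/\sigma)$, then $F(h\Lambda)v_h=F(|\xi|_x)v_h+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from $|v_h(y)|^2\leq Ch^{-n/2}e^{-2\gamma|y-x|^2/h}$. Item (2) follows by differentiation, using (1).

For (3), say that an amplitude $\sum h^ka_k$ has weight $m$ if each $a_k$ vanishes at $x$ to order at least $m-2k$. The corresponding packet is then $O(h^{m/2})$. The operator $-h^2\Delta_A-|\xi|_x^2$ raises the weight by one. Hence
\[
(h^2\Lambda^2-|\xi|_x^2)^mv_h=O(h^{m/2})\qquad\text{for all }m .
\]
So the spectral projection of $v_h$ outside any fixed neighborhood of $h\Lambda=|\xi|_x$ is $O(h^\infty)$, and remains so after applying $h\Lambda$. Since $\|(h\Lambda)^{-1}\|\leq(h\lambda_1)^{-1}$, the claim follows.
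\end{proof}

For $\rho=(x,\xi)\in\R^{2n}$, define the coherent state
\[
e_{\rho,h}(y)=\one_\Omega(y)\,(\pi h)^{-n/4}\exp\Big(\frac{i\,\xi\cdot(y-x)}h-\frac{|y-x|^2}{2h}\Big).
\]
If $x\in\Omega$ and $\xi\neq0$, it is a packet at $\rho$ up to $O(h^\infty)$, and its norm tends to $1$.

\subsection{Gaussian beams}

We recall the construction of Gaussian beams with transversal reflections, see \cite{Ra} and \cite[Chapter 2]{KKL}. It takes place in an arbitrarily small neighborhood of the ray, so it does not involve the singular part of the boundary.

\begin{theorem}[Ralston]\label{thm-beam}
Let $\rho=(x,\xi)$, with $x\in\Omega$, generate a regular ray $(x(t),\xi(t))$. Let $I$ be a compact interval containing $0$ in its interior, $V$ a neighborhood of $\{(t,x(t)):t\in I\}$, and $K\geq1$. There is a family $v_h\in C^\infty(I\times\overline\Omega)$, supported in $V$, with the following properties.
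\begin{itemize}
\item Both $(\partial_t^2-\Delta_A)v_h$ and $v_h|_{I\times\partial\Omega}$ are $O(h^K)$ in $C^2$ norm.
\item If $t\in I$ is not a reflection time, then $v_h(t)$ and $h\partial_tv_h(t)$ are packets at $(x(t),\xi(t))$, up to $O(h^\infty)$.
\item $v_h(0)=e_{\rho,h}+o(1)$ and $h\partial_tv_h(0)=-i|\xi|_x\,e_{\rho,h}+o(1)$.
\end{itemize}
\end{theorem}

Take $V$ away from the singular part of the boundary and from $\{0\}\times\partial\Omega$, and let $u_h$ be the solution of \eqref{wave} with the Cauchy data of $v_h$ at $t=0$. Subtracting a lift of the boundary values of $v_h$ and using the energy estimate gives
\begin{equation}\label{exact}
\sup_{t\in I}\|u_h(t)-v_h(t)\|=O(h^K).
\end{equation}
By Lemma \ref{lem-packet}(3), $\Lambda^{-1}\partial_tv_h(0)=-ie_{\rho,h}+o(1)$. So in the decomposition \eqref{split} of $u_h$,
\begin{equation}\label{fpm}
f_+=e_{\rho,h}+o(1),\qquad f_-=o(1).
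\end{equation}
Consequently, if $t$ is not a reflection time,
\begin{equation}\label{propag}
U(t)e_{\rho,h}=\big(\text{a packet at }(x(t),\xi(t))\big)+o(1).
\end{equation}

\subsection{Action of the Gramian on packets}

\begin{lemma}\label{lem-eigen}
In cases {\rm(I)} and {\rm(B)}, $G$ is bounded. For almost every $\rho\in\Omega\times\R^n$ and every $s$ that is not a reflection time,
\[
G\,U(s)e_{\rho,h}=g(\phi_s\rho)\,U(s)e_{\rho,h}+o(1).
\]
\end{lemma}

\begin{proof}
In both cases we shall write $G=\int U(-t)M(t)U(t)\dd t$, with $M(t)$ uniformly bounded on $L^2(\Omega)$ and compactly supported in $t$. We shall also find scalars $m(t)$ such that, for almost every $t$, the operator $M(t)$ acts on packets at $\phi_{t+s}\rho$ as multiplication by $m(t)$, up to $o(1)$. By \eqref{propag} and dominated convergence, this gives
\[
G\,U(s)e_{\rho,h}=\Big(\int m(t)\dd t\Big)\,U(s)e_{\rho,h}+o(1).
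\]
It then remains to check that $\int m\dd t=g(\phi_s\rho)$.

\smallskip\noindent\emph{Case} (I). Here $M(t)=\chi(t)\one_\omega$. The measure $\mu$ is invariant and its projection on $\Omega$ is absolutely continuous. By Fubini's theorem, for almost every $\rho$ the point $x_\rho(t)$ is a Lebesgue point of $\one_\omega$ for almost every $t$. Lemma \ref{lem-packet}(1) gives $m(t)=\chi(t)\one_\omega(x_\rho(t+s))$, as required.

\smallskip\noindent\emph{Case} (B). Choose a smooth real vector field $X$ that vanishes near $\partial\Omega\setminus\partial_r\Omega$ and satisfies $(X\cdot\nu)(\nu\cdot A\nu)=b$ on $\partial_r\Omega$. Put $Q=\chi(t)\,X\cdot\nabla$. Let $u=\Lambda^{-1}U(t)f$ and $w=\Lambda^{-1}U(t)f'$, where $f$ and $f'$ are finite sums of eigenfunctions. These solutions are smooth up to $\partial_r\Omega$. Green's formula for $Qu$ and $w$ gives the Rellich identity
\[
\int_\R\!\int_{\partial\Omega}\chi\,b\,\partial_\nu u\,\partial_\nu\overline w\dd\sigma\dd t
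=\int_\R\!\int_\Omega\big([\partial_t^2-\Delta_A,Q]u\big)\,\overline w\dd x\dd t .
\]
Since $\partial_tu=-iU(t)f$, this is the required representation, with
\[
M(t)=-2i\chi'\,\Lambda^{-1}(X\cdot\nabla)+\chi''\,\Lambda^{-1}(X\cdot\nabla)\Lambda^{-1}+\chi\,\Lambda^{-1}[-\Delta_A,X\cdot\nabla]\Lambda^{-1}.
\]
Each term is bounded on $L^2$, because $\Lambda^{-1}$ maps $L^2$ into $H^1_0$ and $H^{-1}$ into $L^2$.

Let $v_h$ be a packet at $(x,\xi)$. By Lemma \ref{lem-packet}(3), $v_h=h|\xi|_x^{-1}\Lambda v_h+o(1)$. For a differential operator $L$ of order at most two, with second order symbol $\ell$, items (2) and (3) of that lemma then give
\[
\Lambda^{-1}L\Lambda^{-1}v_h=|\xi|_x^{-1}(h\Lambda)^{-1}h^2Lv_h+o(1)=|\xi|_x^{-2}\ell(x,\xi)\,v_h+o(1).
\]
Likewise $\Lambda^{-1}(X\cdot\nabla)v_h=iz\,v_h+o(1)$, where $z=X(x)\cdot\xi/|\xi|_x$. The principal symbol of $[-\Delta_A,X\cdot\nabla]$ is the Poisson bracket $\{|\xi|_x^2,X\cdot\xi\}=2|\xi|_x^2\,\dot z$, where the dot is the derivative along the ray.

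Thus $m=2\chi'z+2\chi\dot z$, with $z$ evaluated at $\phi_{t+s}\rho$. Integrating between consecutive reflections and using \eqref{reflect},
\[
\int m\dd t=2\sum_k\chi(t_k)\big(z(t_k-0)-z(t_k+0)\big)
=4\sum_k\chi(t_k)\,(X\cdot\nu)\,\frac{\nu\cdot A\xi_k}{\nu\cdot A\nu}=g(\phi_s\rho).\qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas \ref{lem-szego} and \ref{lem-shift}}\label{sec-traces}

\begin{lemma}\label{lem-trace}
For every uniformly bounded family $(B_h)$ of operators on $L^2(\Omega)$,
\[
\frac{\tr(E_hB_hE_h)}{N(1/h)}=\frac1{|\cB|}\int_\cB\langle B_he_{\rho,h},e_{\rho,h}\rangle\dd\rho+o(1).
\]
\end{lemma}

\begin{proof}
For $f\in L^2(\Omega)$, Plancherel's formula gives $\int_{\R^{2n}}|\langle f,e_{\rho,h}\rangle|^2\dd\rho=(2\pi h)^n\|f\|^2$. Hence
\[
(2\pi h)^n\tr(E_hB_hE_h)=\int_{\R^{2n}}\langle B_hE_he_{\rho,h},E_he_{\rho,h}\rangle\dd\rho .
\]
For $\rho\in\cB$, Lemma \ref{lem-packet}(3) gives $E_he_{\rho,h}=e_{\rho,h}+o(1)$. So $\int_\cB\|E_he_{\rho,h}\|^2\dd\rho\to|\cB|$. By \eqref{weyl}, the integral over all of $\R^{2n}$, which equals $(2\pi h)^nN(1/h)$, has the same limit. The complement of $\cB$ therefore contributes $o(1)$. On $\cB$ we remove the projectors by dominated convergence.
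\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-szego}]
For almost every $\rho\in\cB$, both $Ge_{\rho,h}$ and $E_hGE_he_{\rho,h}$ equal $g(\rho)e_{\rho,h}+o(1)$. In particular $g\leq\|G\|$ almost everywhere. It follows that $F(G)e_{\rho,h}$ and $F(E_hGE_h)e_{\rho,h}$ equal $F(g(\rho))e_{\rho,h}+o(1)$, first for polynomials and then for continuous $F$. Apply Lemma \ref{lem-trace} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-shift}]
Fix $\rho\in\cB$ outside a null set, and put $w_m=U(m\tau)e_{\rho,h}$. By \eqref{propag}, these families concentrate at the distinct points $x_\rho(m\tau)$. Together with Lemma \ref{lem-eigen}, this gives
\begin{equation}\label{model}
\langle w_m,w_{m'}\rangle\to\delta_{mm'},\qquad U(\tau)w_m=w_{m+1},\qquad Gw_m=g(\phi_{m\tau}\rho)w_m+o(1).
\end{equation}
In particular $g(\phi_{m\tau}\rho)\leq\|G\|$, so $B_\rho$ is bounded.

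For $m\neq0$, Lemma \ref{lem-trace} with $B_h=U(m\tau)$ shows that
\[
\frac1{N(\lambda)}\sum_{\lambda_j\leq\lambda}e^{-im\tau\lambda_j}\to0 .
\]
Item (1) follows from Weyl's criterion.

If $F$ is a polynomial and $\psi$ a trigonometric polynomial, then $F(B)$ is a finite combination of words in $G$ and $U(\pm\tau)$. So \eqref{model} gives $\langle F(B)w_0,w_0\rangle\to\langle F(B_\rho)\delta_0,\delta_0\rangle$. By uniform approximation, this extends to continuous $\psi$ and then to continuous $F$. Item (2) follows from Lemma \ref{lem-trace}.
\end{proof}

\section{Further observability results}\label{sec-further}

\subsection{Statement of the results}

One might hope to go beyond the critical density by accepting a weaker norm of the data. This is not possible. Let $\overline\theta(\omega,T)$ be the measure of the set of rays that meet $\overline\omega$ during $[0,T]$. It equals $\theta(\omega,T)$ if, for instance, $\omega$ is a smooth open set with $\overline\omega\subset\Omega$.

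\begin{theorem}[Infinite loss above the threshold]\label{thm-loss}
If $\overline d(J)>\overline\theta(\omega,T)$, there are no $M\geq0$ and $c>0$ such that
\begin{equation}\label{weak}
c\,\big(\|\Lambda^{-M}u_0\|^2+\|\Lambda^{-M-1}u_1\|^2\big)\leq\int_0^T\!\!\int_\omega|u|^2\dd x\dd t
\end{equation}
holds for all solutions with modes in $J$.
\end{theorem}

When the time is left free, ergodicity can be replaced by a weaker condition, which is also necessary.

\begin{theorem}[Observation from every open set]\label{thm-dense}
The following properties are equivalent.
\begin{enumerate}
\item For almost every $\rho$, the set $\{x_\rho(t):t>0\}$ is dense in $\Omega$.
\item For every $p<1$, there is a set $J$ with $\underline d(J)\geq p$ which is observable from each non-empty open set $\omega$, in some time depending on $\omega$.
\end{enumerate}
\end{theorem}

Property (1) holds for ergodic billiards. It also holds for all polygons whose angles are rational multiples of $\pi$, by \cite{KMS}.

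\begin{corollary}[Schr\"odinger equation]\label{cor-schr}
Let $\omega$ be measurable and $0<p<\theta(\omega)$. There is a set $J$ of density $p$ such that, for every $T>0$,
\begin{equation}\label{schr}
\|f\|^2\leq C_T\int_0^T\!\!\int_\omega|e^{it\Delta_A}f|^2\dd x\dd t,\qquad f\in H_J .
\end{equation}
If almost every ray is dense, then for every $p<1$ a single set $J$ with $\underline d(J)\geq p$ satisfies \eqref{schr} for all non-empty open sets $\omega$ and all $T>0$.
\end{corollary}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm-loss}]
Assume \eqref{weak}, and let $G$ be the Gramian with $\chi=\one_{(0,T)}$. Then $G\geq2ch^{2M}$ on $H_J\cap\Ran E_h$. Put
\[
B_h=F(h^{-2M}E_hGE_h),\qquad F(\sigma)=\min\big(1,\sigma/(2c)\big).
\]
We have $0\leq B_h\leq1$, and $\tr(E_hB_hE_h)\geq\#\{j\in J:\lambda_j\leq1/h\}$ by the min-max principle. We claim that $\langle B_he_{\rho,h},e_{\rho,h}\rangle\to0$ for every $\rho=(x,\xi)\in\cB$ whose ray is regular and avoids $\overline\omega$ during $[0,T]$. Lemma \ref{lem-trace} then gives $\overline d(J)\leq\overline\theta(\omega,T)$, which proves the theorem.

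Such a ray avoids $\overline\omega$ during $I=[-\eta,T+\eta]$ for some $\eta>0$. Apply Theorem \ref{thm-beam} with $K>M$ and with $V$ disjoint from $\R\times\omega$. By \eqref{exact}, $\|u_h(t)\|_{L^2(\omega)}=O(h^K)$ on $I$.

Choose $\zeta\in C_c^\infty((0,1))$ with $\zeta(|\xi|_x)=1$, and write $\zeta(\sigma)=\int k(s)e^{-is\sigma}\dd s$ with $k$ in the Schwartz class. Let $f_+$ be the component of $u_h$ in \eqref{split}, and put $\widetilde e=\zeta(h\Lambda)f_+$. Then $\widetilde e\in\Ran E_h$, and $\widetilde e=e_{\rho,h}+o(1)$ by \eqref{fpm} and Lemma \ref{lem-packet}(3). Since $\zeta(-h\Lambda)=0$,
\[
U(t)\widetilde e=\int_\R k(s)\,u_h(t+hs)\dd s .
\]
For $t\in[0,T]$, the region $|s|\leq\eta/h$ contributes $O(h^K)$ in $L^2(\omega)$. The rest is $O(h^\infty)$, because $u_h$ is bounded in $L^\infty(\R;L^2)$. Hence
\[
\langle B_h\widetilde e,\widetilde e\rangle\leq(2c)^{-1}h^{-2M}\langle G\widetilde e,\widetilde e\rangle=O(h^{2K-2M}),
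\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dense}]
Let $(\omega_i)$ be a countable basis of non-empty open sets of $\Omega$. Property (1) means that $\theta(\omega_i)=1$ for all $i$. By Theorem \ref{thm-main}(1), it follows from (2).

Conversely, assume (1), and choose $\varepsilon_i\in(0,1)$ with $2\sum\varepsilon_i\leq1-p$. Theorem \ref{thm-main}(2) gives sets $J_i$ of density $1-\varepsilon_i$, observable from $\omega_i$ in some time $T_i$. Apply Lemma \ref{lem-inter} with $J_0=\N$. By Lemma \ref{lem-wave}(2), the resulting set is observable from each $\omega_i$ in time $T_i+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-schr}]
We use the following abstract result, see \cite{Mi} and \cite[Section 6.7]{TW}. Let $A_0$ be positive and self-adjoint with compact resolvent, and let $C_0$ be bounded. If $w''+A_0w=0$ is exactly observable through $C_0w'$ in some time, then $z'=\pm iA_0z$ is exactly observable through $C_0z$ in every time.

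Apply it to $A_0=\Lambda^2|_{H_J}$ and $C_0=\one_\omega$, with $J$ given by Theorem \ref{thm-main} or Theorem \ref{thm-dense}. The hypothesis is \eqref{obs} for the solution $w'$.
\end{proof}

\section{Control theoretical consequences}\label{sec-control}

Let $\omega$ be measurable, and consider
\begin{equation}\label{ctrl}
\partial_t^2y-\Delta_Ay=\one_\omega v\quad\text{in }(0,\infty)\times\Omega,\qquad y=0\quad\text{on }(0,\infty)\times\partial\Omega .
\end{equation}
We write $Y=(y,\partial_ty)$, and equip $\mathcal E=H^1_0(\Omega)\times L^2(\Omega)$ with the norm $\|Y\|_{\mathcal E}^2=\|\Lambda y\|^2+\|\partial_ty\|^2$. If $u$ is a finite energy solution of \eqref{wave} with modes in $J$, and $W=(u,\partial_tu)$, then
\begin{equation}\label{dual}
\langle\Pi_JY(T),W(T)\rangle_{\mathcal E}-\langle\Pi_JY(0),W(0)\rangle_{\mathcal E}=\int_0^T\!\!\int_\omega v\,\partial_t\overline u\dd x\dd t .
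\end{equation}
Moreover, applying \eqref{obs} to $\partial_tu$ shows that $J$ is observable with constant $c$ if and only if all such solutions satisfy
\begin{equation}\label{obs-E}
c\,\|W(0)\|_{\mathcal E}^2\leq\int_0^T\!\!\int_\omega|\partial_tu|^2\dd x\dd t .
\end{equation}

\subsection{Exactly controllable modes}

Say that $J$ is \emph{exactly controllable in time $T$} if, for all $Y_0,Y_T\in\mathcal E$, some $v\in L^2((0,T)\times\omega)$ drives the solution of \eqref{ctrl} from $Y(0)=Y_0$ to a state with $\Pi_JY(T)=\Pi_JY_T$.

\begin{theorem}
A set is exactly controllable in time $T$ if and only if it is observable in time $T$. Hence the supremum of the densities of the exactly controllable sets is $\theta(\omega,T)$. For $0<p<\theta(\omega,T)$ and $0<c<c_p$, some set $J$ of density $p$ is exactly controllable with
\[
\|v\|_{L^2((0,T)\times\omega)}\leq c^{-1/2}\big(\|\Pi_JY_0\|_{\mathcal E}+\|\Pi_JY_T\|_{\mathcal E}\big).
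\]
\end{theorem}

\begin{proof}
This is the duality of \cite{Li}. By \eqref{dual} with $Y(0)=0$, the adjoint of the map $v\mapsto\Pi_JY(T)$ is $W(T)\mapsto\partial_tu|_{(0,T)\times\omega}$. The first map is onto $\Pi_J\mathcal E$, with a right inverse of norm at most $c^{-1/2}$, exactly when \eqref{obs-E} holds. A nonzero $Y_0$ is handled by subtracting its free evolution. The remaining assertions follow from Theorem \ref{thm-main}.
\end{proof}

In the same way, the sets of Theorems \ref{thm-univ} and \ref{thm-dense} are exactly controllable from all the interior regions described there.

\subsection{Exponentially stabilizable modes}

Say that $J$ is \emph{exponentially stabilizable} if there are $C,\delta>0$ such that every $Y_0\in\mathcal E$ admits a control with
\[
\|v\|_{L^2((0,\infty)\times\omega)}\leq C\|Y_0\|_{\mathcal E},\qquad\|\Pi_JY(t)\|_{\mathcal E}\leq Ce^{-\delta t}\|Y_0\|_{\mathcal E}\quad(t\geq0).
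\]

\begin{theorem}
The supremum of the densities of the exponentially stabilizable sets is $\theta(\omega)$. For every set $J$ that is observable in some time, stabilization is achieved by the feedback $v=-\Pi_J\partial_ty$, and the total energy of the solution stays bounded.
\end{theorem}

\begin{proof}
Let $J$ be observable in time $T$ with constant $c$, and use this feedback. We follow Haraux \cite{Ha}. The projection $z=\Pi_Jy$ solves $\partial_t^2z-\Delta_Az=-\Pi_J\one_\omega\partial_tz$. With $Z=(z,\partial_tz)$ and $D=\|\partial_tz\|_{L^2((0,T)\times\omega)}$, we have
\[
\|Z(0)\|_{\mathcal E}^2-\|Z(T)\|_{\mathcal E}^2=2D^2 .
\]
Let $u$ be the free solution with data $Z(0)$. Duhamel's formula gives $\|\partial_tu\|_{L^2((0,T)\times\omega)}\leq(1+T)D$. By \eqref{obs-E},
\[
\|Z(T)\|_{\mathcal E}^2\leq\big(1-2c(1+T)^{-2}\big)\|Z(0)\|_{\mathcal E}^2 .
\]
Iterating, $Z$ decays exponentially, and so does $v$. In particular $v\in L^1((0,\infty);L^2)$, so $Y$ is bounded in $\mathcal E$.

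Conversely, let $J$ be exponentially stabilizable, and choose $T$ with $Ce^{-\delta T}\leq1/2$. Given a free solution $u$ with modes in $J$, apply \eqref{dual} with $Y(0)=W(0)$ and the stabilizing control. We obtain
\[
\tfrac12\|W(0)\|_{\mathcal E}^2\leq C\,\|W(0)\|_{\mathcal E}\,\|\partial_tu\|_{L^2((0,T)\times\omega)} .
\]
So $J$ is observable in time $T$. Thus stabilizability is equivalent to observability in some time, and Theorem \ref{thm-main} concludes the proof.
\end{proof}

\begin{rema}
These results concern the projection $\Pi_JY$. The control also excites the modes outside $J$, and we do not prescribe their final state. The situation is the same in \cite{DEZ}, with the restriction to $\mathcal O$ in place of $\Pi_J$.
\end{rema}

\section{Extensions, open problems and perspectives}\label{sec-open}

\subsection{An exact universal threshold}
Theorem \ref{thm-univ} does not decide the case $p\leq\theta(\omega,T)<q$. Does an ergodic billiard have a set of density $p$ that is observable for all open $\omega$ and all $T$ with $\theta(\omega,T)>p$? Our proof loses a little density for each observation region, and we do not know how to recover it.

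\subsection{Explicit sets of modes}
The starting set $J_0$ in Theorem \ref{thm-univ} depends only on the eigenvalues. The modes removed from it are found by the greedy procedure of Lemma \ref{lem-matrix}, which requires the Gramian. An explicit description of the removed modes would be useful for computations.

\subsection{The optimal constant}
Let $\gamma_p$ be the largest $\gamma$ with $\mu\{g_{\omega,T}\geq\gamma\}\geq p$. By Theorem \ref{thm-main}, the supremum of the observability constants of sets of density $p$ lies between $c_p$ and $\gamma_p/2$. Its exact value may depend on the eigenfunctions, and not only on the rays.

\subsection{The Schr\"odinger equation}
Corollary \ref{cor-schr} shows that the critical density for the Schr\"odinger equation is at least $\theta(\omega)$. We have not proved the converse. It involves propagation over lengths comparable to the frequency, which the Gaussian beams used here do not reach.

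\end{document}
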